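\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\Up}{\Upsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf A note on the Betke--Weil conjecture for mixed volumes and the minimal position for intrinsic volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
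This note has two aims. The first is to prove the reverse Alexandrov--Fenchel inequality conjectured by Betke and Weil, which bounds a mixed volume from above by a product of intrinsic volumes. We prove it for arbitrary compact convex sets and arbitrary multiplicities, with its equality cases and a stability estimate of optimal order. It follows from a stronger inequality of Hadamard--Fischer type. The second aim is to show that $s\mapsto V_j(e^{sA}K)$ is log-convex for every symmetric matrix $A$. Consequently, the volume preserving linear image of a convex body that minimizes $V_j$ is unique up to orthogonal maps, and is characterized by the isotropy of its $j$-th area measure. The main step is a deformation of the Cartesian product $K\times L$ into the Minkowski sum $K+L$, along which the coefficients of the Steiner polynomial do not increase.
\end{abstract}

\section{Introduction}

We work in $\R^n$, $n\geq2$, with inner product $\langle\cdot,\cdot\rangle$, norm $|\cdot|$, origin $o$, unit ball $B_2^n$ and unit sphere $\Sn$. The volume of $B_2^d$ is $\kappa_d$, with $\kappa_0=1$. For a subspace $E$, we write $P_E$ for the orthogonal projection onto $E$ and $K|E:=P_EK$. Compact convex sets are assumed to be non-empty, and those with interior points are called {\it convex bodies}. The linear span of $K-K$ is denoted by $\lin K$.

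If $K_1,\dots,K_m$ are compact convex sets, the volume of $\lambda_1K_1+\dots+\lambda_mK_m$ is a polynomial in $\lambda_1,\dots,\lambda_m\geq0$. Its coefficient at $\lambda_1^{\alpha_1}\cdots\lambda_m^{\alpha_m}$ is
$$\frac{n!}{\alpha_1!\cdots\alpha_m!}\,V(K_1[\alpha_1],\dots,K_m[\alpha_m]),$$
where $V$ is the {\it mixed volume} and $K[\alpha]$ stands for $\alpha$ copies of $K$. The {\it intrinsic volumes} are $V_j(K)=\binom nj\kappa_{n-j}^{-1}V(K[j],B_2^n[n-j])$. They do not depend on the dimension of the ambient space, and $V_j$ is the $j$-dimensional volume on sets of dimension at most $j$.

The Alexandrov--Fenchel inequality (see \cite{Sch14}) gives the lower bound
$$V(K_1[\alpha_1],\dots,K_m[\alpha_m])\geq V_n(K_1)^{\alpha_1/n}\cdots V_n(K_m)^{\alpha_m/n}.$$
Two non-parallel segments in the plane show that there is no upper bound of this form. Betke and Weil \cite{BW} conjectured a sharp upper bound in terms of intrinsic volumes. In the formulation of B\"or\"oczky and Hug \cite{BH22}, the conjecture says that, for positive integers with $\alpha_1+\dots+\alpha_m=n$,
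\begin{equation}\label{eq-BW}
\frac{n!}{\alpha_1!\cdots\alpha_m!}\,V(K_1[\alpha_1],\dots,K_m[\alpha_m])\leq V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m).
\end{equation}
If $\dim K_i\geq\alpha_i$ for all $i$, equality should hold only for sets that lie in pairwise orthogonal affine subspaces. The following two cases are known.

\begin{oldtheorem}\label{old-A}(\cite{BW} for $n=2$, \cite{BH20} in general.)
Inequality \eqref{eq-BW} holds if $m=2$, $\alpha_1=1$ and $\alpha_2=n-1$.
\end{oldtheorem}

\begin{oldtheorem}\label{old-B}\cite{BH22}
Inequality \eqref{eq-BW} holds if all the sets $K_i$, with at most one exception, are zonoids.
\end{oldtheorem}

The papers \cite{BH20,BH22} also treat equality and stability. Theorem \ref{old-B} extends results of Hug, Schneider \cite{HS} and Artstein-Avidan, Florentin, Ostrover \cite{AFO}, in which some of the entries are balls. For $m=2$, $\alpha_1=k$ and arbitrary sets, the B\'ezout type inequality of Xiao \cite{Xi} yields \eqref{eq-BW} with the extra factor $\kappa_k\kappa_{n-k}/\kappa_n$, which is exponentially large when $k$ is near $n/2$. To our knowledge, \eqref{eq-BW} has remained open even for three convex bodies in $\R^3$.

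We prove a stronger statement. For a $k$-tuple $\cK=(K_1,\dots,K_k)$ of compact convex sets, $1\leq k\leq n$, put
\begin{equation}\label{eq-Up}
\Up(\cK):=\frac{n!}{(n-k)!\,\kappa_{n-k}}\,V(K_1,\dots,K_k,B_2^n[n-k]).
\end{equation}
This is the coefficient of $\lambda_1\cdots\lambda_k$ in $V_k(\lambda_1K_1+\dots+\lambda_kK_k)$. Thus $\Up(K[k])=k!V_k(K)$, and for segments $\Up([o,w_1],\dots,[o,w_k])^2$ is the Gram determinant of $w_1,\dots,w_k$. Our first main result extends the Hadamard--Fischer inequality from segments to all compact convex sets.

\begin{theorem}\label{thm-main}
Let $k,l\geq1$, $k+l\leq n$, and let $\cK=(K_1,\dots,K_k)$ and $\cL=(L_1,\dots,L_l)$ be tuples of compact convex sets in $\R^n$. Then
\begin{equation}\label{eq-main}
\Up(\cK,\cL)\leq\Up(\cK)\,\Up(\cL).
\end{equation}
If the right hand side is positive, equality holds if and only if $\lin(K_1+\dots+K_k)$ and $\lin(L_1+\dots+L_l)$ are orthogonal.
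\end{theorem}

\begin{corollary}\label{cor-BW}
Let $m\geq2$, let $\alpha_1,\dots,\alpha_m$ be positive integers with sum $k\leq n$, and let $K_1,\dots,K_m$ be compact convex sets in $\R^n$. Then
$$\frac{n!}{\alpha_1!\cdots\alpha_m!\,(n-k)!}\,V(K_1[\alpha_1],\dots,K_m[\alpha_m],B_2^n[n-k])\leq\kappa_{n-k}\,V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m).$$
If $\dim K_i\geq\alpha_i$ for all $i$, equality holds if and only if the subspaces $\lin K_i$ are pairwise orthogonal. In particular (case $k=n$), the Betke--Weil conjecture is true.
\end{corollary}

Summing over the multiplicities, with $m=2$, gives $V_j(K+L)\leq V_j(K\times L)$ for every $j$.

One step of the proof resembles an argument of Patsalos and Saroglou \cite{PS}. They showed that, for $2\leq j\leq n-1$ and $p\in[0,1)$, the $L_p$-Brunn--Minkowski inequality for $V_j$ fails in the class of symmetric convex bodies. To do so, they take Cartesian products with a segment, on which intrinsic volumes factor, and isolate one term of the product formula by dilating the segment. We allow both factors to be arbitrary and isolate a term by dilating all the sets independently. This identifies the right hand side of \eqref{eq-main} as a mixed volume of sets placed in the two factors of $\R^n\times\R^n$. The new step is to turn one factor onto the other, and to show that this mixed volume does not increase on the way.

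The monotonicity rests on a formula of Schl\"afli type (Lemma \ref{lem-first}). Such formulas are classical; see Cheeger, M\"uller, Schrader \cite{CMS} for Lipschitz--Killing curvatures of piecewise flat spaces. Their use along a motion in a space of higher dimension is familiar from Alexander \cite{Al} and Bezdek, Connelly \cite{BC}, and our deformation resembles Slepian's interpolation of covariances \cite{Sl}.

The second derivative under linear maps can be computed in the same way. For volume, the log-Brunn--Minkowski inequality was conjectured in \cite{BLYZ}, and a proof has been announced in \cite{OA}. For $V_1$ the reverse inequality holds, which is the starting point of the counterexamples in \cite{PS}. Our second main result is a reverse inequality for every index, along linear images. We write $T\cK:=(TK_1,\dots,TK_k)$.

\begin{theorem}\label{thm-logconvex}
Let $1\leq k\leq n-1$, let $\cK$ be a $k$-tuple of compact convex sets with $\Up(\cK)>0$, and let $A$ be a symmetric $n\times n$ matrix. Then $s\mapsto\log\Up(e^{sA}\cK)$ is convex on $\R$. It is strictly convex if the members of $\cK$ are convex bodies and $A$ is not a multiple of the identity $I$.
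\end{theorem}

Let $S_j(K,\cdot)$ be the area measure of order $j$ of $K$. A measure $\mu$ on $\Sn$ is {\it isotropic} if $\int u\otimes u\,d\mu(u)$ is a multiple of $I$. A convex body $K$ is in {\it minimal $V_j$-position} if $V_j(K)\leq V_j(TK)$ for all $T\in SL(n)$.

\begin{oldtheorem}\label{old-C}\cite{Pe,GM}
Let $1\leq j\leq n-1$. If $K$ is in minimal $V_j$-position, then $S_j(K,\cdot)$ is isotropic. For $j=1$ and $j=n-1$ the converse is also true, and the position is unique up to orthogonal maps.
\end{oldtheorem}

The case $j=n-1$ is due to Petty and the rest to Giannopoulos and Milman. We know of no earlier proof of the converse, or of uniqueness, for $2\leq j\leq n-2$. Both follow from Theorem \ref{thm-logconvex}.

\begin{corollary}\label{cor-position}
Let $1\leq j\leq n-1$. A convex body $K$ is in minimal $V_j$-position if and only if $S_j(K,\cdot)$ is isotropic. In that case, $V_j(TK)>V_j(K)$ for every $T\in SL(n)$ that is not orthogonal.
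\end{corollary}

Our third main result uses both variation formulas. It is a stability version of \eqref{eq-BW}.

\begin{theorem}\label{thm-stability}
There is a constant $C$, depending only on $n$, with the following property. Let $m\geq2$, let $\alpha_1,\dots,\alpha_m$ be positive integers with sum $n$, and let $K_1,\dots,K_m$ be compact convex sets with $\dim K_i\geq\alpha_i$. Suppose that, for some $\varepsilon\geq0$,
$$\frac{n!}{\alpha_1!\cdots\alpha_m!}\,V(K_1[\alpha_1],\dots,K_m[\alpha_m])\geq(1-\varepsilon)\,V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m).$$
Then there is an orthogonal decomposition $\R^n=E_1\oplus\dots\oplus E_m$, with $\dim E_i=\alpha_i$, such that for all $i$
$$V_{\alpha_i}(K_i|E_i)\geq(1-C\varepsilon)V_{\alpha_i}(K_i)\qquad\text{and}\qquad\diam(K_i|E_i^\perp)\leq C\sqrt\varepsilon\,\diam K_i.$$
\end{theorem}

The example at the end of Section 5 shows that both powers of $\varepsilon$ are optimal.

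\section{Preliminaries}

The facts about mixed volumes, area measures and polytopes used below can be found in Schneider \cite{Sch14}. The dimension $n$ is arbitrary, and we shall also apply the formulas in dimension $2n$.

The functional $\Up$ is symmetric, continuous in the Hausdorff metric, and monotone and translation invariant in each entry. It is unchanged if one isometric embedding is applied to all the entries. Moreover, $\Up(\cK)>0$ if and only if there are linearly independent vectors $w_i\in K_i-K_i$, $i=1,\dots,k$.

Let $k\leq n-1$, and let $S(\cK,\cdot)$ be the mixed area measure of $K_1,\dots,K_k,B_2^n[n-k-1]$. Thus $S(K[j],\cdot)=S_j(K,\cdot)$. Define the symmetric matrix
\begin{equation}\label{eq-Pi}
\Pi(\cK):=\Up(\cK)I-\frac{(n-1)!}{(n-k-1)!\,\kappa_{n-k}}\int_{\Sn}u\otimes u\,dS(\cK,u).
\end{equation}
It depends continuously on $\cK$, because mixed area measures are weakly continuous.

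For $T\in GL(n)$, we have
$$V(T\cK,B_2^n[n-k])=|\det T|\,V(\cK,(T^{-1}B_2^n)[n-k]),$$
and the support function of $T^{-1}B_2^n$ is $u\mapsto|T^{-t}u|$. As an element of $C^2(\Sn)$, this function depends real analytically on $T$. Every $f\in C^2(\Sn)$ is a difference of two support functions that are bounded by a constant multiple of $\|f\|_{C^2}$. Hence the mixed volume extends, in its last $n-k$ entries, to a bounded multilinear form on $C^2(\Sn)$. It follows that $T\mapsto\Up(T\cK)$ is real analytic on $GL(n)$. Since the derivative of $|e^{-sA^t}u|$ at $s=0$ is $-\langle Au,u\rangle$, we also get
\begin{equation}\label{eq-Pi-der}
\frac d{ds}\Big|_{s=0}\Up(e^{sA}\cK)=\tr(\Pi(\cK)A)\qquad\text{for every matrix }A.
\end{equation}

Now let $K_1,\dots,K_k$ be polytopes, $k\leq n$, and put $K=K_1+\dots+K_k$. For a non-empty face $F$ of $K$ (possibly $K$ itself), let $P_F$ be the projection onto $\lin F$, let $P_F^\perp=I-P_F$, and let $N_F\subseteq(\lin F)^\perp$ be the normal cone. The external angle at $F$ is
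$$\gamma_F=\int_{N_F}e^{-\pi|z|^2}dz,$$
where $dz$ is Lebesgue measure on $(\lin F)^\perp$. One has $V_k(K)=\sum_{\dim F=k}V_k(F)\gamma_F$.

Each face is a sum $F=F_1+\dots+F_k$ of faces of the $K_i$. For $\lambda_1,\dots,\lambda_k>0$, the faces of $K_\lambda:=\sum\lambda_iK_i$ are the sets $F_\lambda:=\sum\lambda_iF_i$, and $F_\lambda$ has the same direction space and the same normal cone as $F$. The volume $V_{\dim F}(F_\lambda)$ is a homogeneous polynomial in $\lambda$, of degree $\dim F$, with non-negative coefficients. Let $v_F\geq0$ be its coefficient at $\lambda_1\cdots\lambda_k$, so that $v_F=0$ unless $\dim F=k$. Then $\Up(\cK)=\sum_Fv_F\gamma_F$. More generally,
\begin{equation}\label{eq-faces}
\Up(T\cK)=\sum_Fv_F\,J_F(T)\,\gamma_F(T),\qquad T\in GL(n),
\end{equation}
where $J_F(T)$ is the Jacobian of $T$ on $\lin F$ and $\gamma_F(T)$ is the external angle of $TK$ at $TF$.

The normal cone of $TK$ at $TF$ is $T^{-t}N_F$. Therefore
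\begin{equation}\label{eq-angle}
\gamma_F(T)=J_F^\perp(T^{-t})\int_{N_F}e^{-\pi|T^{-t}z|^2}dz,
\end{equation}
where $J_F^\perp$ denotes the Jacobian on $(\lin F)^\perp$. In particular, if $\dim F=k$ and $a|x|\leq|Tx|\leq b|x|$ for all $x$, then
\begin{equation}\label{eq-compare}
J_F(T)\geq a^k,\qquad (a/b)^{n-k}\gamma_F\leq\gamma_F(T)\leq(b/a)^{n-k}\gamma_F.
\end{equation}

For a function $\varphi=\varphi(P,z)$ of a projection $P$ and a vector $z$, which is polynomial in $z$, set
$$\cI[\varphi]:=\sum_Fv_F\int_{N_F}\varphi(P_F,z)\,e^{-\pi|z|^2}dz .$$
Thus $\cI$ is a positive functional and $\cI[1]=\Up(\cK)$. We write $P^\perp=I-P$. The next lemma is obtained by integrating by parts in Hadwiger's integral for the Wills functional \cite{Ha}.

\begin{lemma}\label{lem-parts}
Let $\cK$ be a tuple of polytopes. For every matrix $A$,
\begin{equation}\label{eq-id1}
\cI\big[\tr(AP^\perp)\big]=2\pi\,\cI\big[\langle Az,z\rangle\big].
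\end{equation}
If $A$ is symmetric, then also
\begin{equation}\label{eq-id2}
\cI\big[(\tr AP^\perp)^2-\tr(AP^\perp AP^\perp)\big]=2\pi\,\cI\big[\tr(AP^\perp)\langle Az,z\rangle-|P^\perp Az|^2\big].
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$. For $x\in\R^n$, let $z(x)$ be $x$ minus the point of $K_\lambda$ nearest to $x$, and put $\omega=e^{-\pi|z|^2}$. The map $z$ is Lipschitz. The space is tiled by the orthogonal sums $F_\lambda+N_F$, and $Dz=P_F^\perp$ in the interior of such a cell. Hence $D\omega=-2\pi\omega z$ almost everywhere. If $P(x)=P_F$ on the cell of $F$, Fubini's theorem gives
$$\int_{\R^n}\varphi(P(x),z(x))\,\omega(x)\,dx=\sum_FV_{\dim F}(F_\lambda)\int_{N_F}\varphi(P_F,z)e^{-\pi|z|^2}dz .$$
This is a polynomial in $\lambda$, and $\cI[\varphi]$ is its coefficient at $\lambda_1\cdots\lambda_k$. So it suffices to prove both identities for the integrals over $\R^n$.

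Let $X=Az$, so that $DX=AP^\perp$. Since $\omega$ has Gaussian decay,
$$\int\omega\dv X\,dx=2\pi\int\omega\langle z,X\rangle\,dx.$$
This gives \eqref{eq-id1}. For smooth vector fields,
$$\dv\big((\dv X)X-(DX)X\big)=(\dv X)^2-\tr\big((DX)^2\big).$$
By mollification, this holds in the sense of distributions for our Lipschitz field. Testing it against $\omega$, we find
$$\int\omega\big((\dv X)^2-\tr((DX)^2)\big)dx=2\pi\int\omega\big(\langle z,X\rangle\dv X-\langle z,(DX)X\rangle\big)dx.$$
For symmetric $A$ we have $\langle z,(DX)X\rangle=|P^\perp Az|^2$, and \eqref{eq-id2} follows.
\end{proof}

\section{The reverse inequality for arbitrary convex sets}

This section contains the proofs of Theorem \ref{thm-main} and Corollary \ref{cor-BW}. We begin with the Schl\"afli type formula. It says that the external angles in \eqref{eq-faces} need not be differentiated.

\begin{lemma}\label{lem-first}
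Let $\cK$ be a tuple of polytopes and let $s\mapsto T_s$ be a smooth curve in $GL(n)$. Then
$$\frac d{ds}\Up(T_s\cK)=\sum_Fv_F\,\gamma_F(T_s)\,\frac d{ds}J_F(T_s).$$
\end{lemma}

\begin{proof}
To prove the formula at $s_0$, we may replace $\cK$ by $T_{s_0}\cK$ and $T_s$ by $T_sT_{s_0}^{-1}$. So assume $T_{s_0}=I$, and let $A$ be the derivative of $T_s$ at $s_0$. By \eqref{eq-angle},
\begin{equation}\label{eq-angle-der}
\frac d{ds}\Big|_{s=s_0}\gamma_F(T_s)=\int_{N_F}\big(2\pi\langle Az,z\rangle-\tr(AP_F^\perp)\big)e^{-\pi|z|^2}dz.
\end{equation}
By \eqref{eq-id1}, the sum of these derivatives with the weights $v_F$ is zero. Now differentiate \eqref{eq-faces}.
\end{proof}

The derivative of $J_F(e^{sA})$ at $s=0$ is $\tr(AP_F)$. Comparing Lemma \ref{lem-first} with \eqref{eq-Pi-der}, we see that for polytopes and $k\leq n-1$,
\begin{equation}\label{eq-Pi-faces}
\Pi(\cK)=\sum_Fv_F\gamma_FP_F .
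\end{equation}
This is a form of one of McMullen's relations between tensor valuations \cite{Mc}. By approximation, all $k$-tuples of compact convex sets satisfy
\begin{equation}\label{eq-Pi-bounds}
0\leq\Pi(\cK)\leq\Up(\cK)I,\qquad\tr\Pi(\cK)=k\,\Up(\cK).
\end{equation}

Next we record the product formula. Given $\cK$ and $\cL$ in $\R^n$, consider the $(k+l)$-tuple
$$\cK\boxtimes\cL:=\big(K_1\times\{o\},\dots,K_k\times\{o\},\ \{o\}\times L_1,\dots,\{o\}\times L_l\big)$$
in $\R^n\times\R^n$. Suppose that all the sets are polytopes. The sum of the members of $\cK\boxtimes\cL$ is $(\sum K_i)\times(\sum L_i)$. Its faces are the products $F\times G$ of faces of the two factors, and $N_{F\times G}=N_F\times N_G$. The volume of $F_\lambda\times G_\mu$ is the product of a polynomial in $\lambda$ and a polynomial in $\mu$. Hence
\begin{equation}\label{eq-product-faces}
v_{F\times G}=v_Fv_G,\qquad\gamma_{F\times G}=\gamma_F\gamma_G.
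\end{equation}
Summing over the faces and approximating, we obtain for arbitrary compact convex sets
\begin{equation}\label{eq-product}
\Up(\cK\boxtimes\cL)=\Up(\cK)\Up(\cL).
\end{equation}

\begin{proposition}\label{prop-deficit}
Under the assumptions of Theorem \ref{thm-main},
$$\Up(\cK,\cL)\leq\Up(\cK)\Up(\cL)-c_n\tr\big(\Pi(\cK)\Pi(\cL)\big),\qquad c_n:=\frac1{(2n+1)(2n+2)}.$$
\end{proposition}

\begin{proof}
All the terms are continuous, so we may assume that the sets are polytopes. For $\rho\in[0,1]$, define a linear map of $\R^n\times\R^n$ by
$$T_\rho(x,y)=\big(x+\rho y,\ \sqrt{1-\rho^2}\,y\big).$$
It satisfies
\begin{equation}\label{eq-metric}
|T_\rho(x,y)|^2=|x|^2+2\rho\langle x,y\rangle+|y|^2.
\end{equation}
The function $\Phi(\rho):=\Up(T_\rho(\cK\boxtimes\cL))$ is continuous on $[0,1]$. Since $T_0=I$, formula \eqref{eq-product} gives $\Phi(0)=\Up(\cK)\Up(\cL)$. Since $T_1(x,y)=(x+y,o)$, we have $\Phi(1)=\Up(\cK,\cL)$.

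Let $0\leq\rho<1$, so that $T_\rho$ is invertible. By \eqref{eq-product-faces}, only the faces $F\times G$ with $\dim F=k$ and $\dim G=l$ carry a non-zero weight. Fix such a face. Choose orthonormal bases $(f_i)$ of $\lin F$ and $(g_r)$ of $\lin G$, and let $H$ be the $k\times l$ matrix $(\langle f_i,g_r\rangle)$. The eigenvalues $\tau_1,\dots,\tau_k$ of $HH^t$ lie in $[0,1]$, and their sum is $\tr(P_FP_G)$. By \eqref{eq-metric},
$$J_{F\times G}(T_\rho)^2=\det\begin{pmatrix}I&\rho H\\ \rho H^t&I\end{pmatrix}=\prod_{i=1}^k(1-\rho^2\tau_i).$$
Therefore
\begin{equation}\label{eq-J-der}
\frac d{d\rho}J_{F\times G}(T_\rho)=-J_{F\times G}(T_\rho)\sum_{i=1}^k\frac{\rho\tau_i}{1-\rho^2\tau_i}\leq-\rho\,J_{F\times G}(T_\rho)\tr(P_FP_G).
\end{equation}

By \eqref{eq-metric} again, \eqref{eq-compare} applies in dimension $2n$ with $a=\sqrt{1-\rho}$ and $b=\sqrt{1+\rho}\geq1$. It gives
\begin{equation}\label{eq-weight}
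J_{F\times G}(T_\rho)\,\gamma_{F\times G}(T_\rho)\geq\Big(\frac{1-\rho}{1+\rho}\Big)^n\gamma_F\gamma_G\geq(1-\rho)^{2n}\gamma_F\gamma_G.
\end{equation}
We insert \eqref{eq-J-der} and \eqref{eq-weight} in Lemma \ref{lem-first} and use \eqref{eq-Pi-faces}. The result is
$$\Phi'(\rho)\leq-\rho(1-\rho)^{2n}\sum_{F,G}v_F\gamma_F\,v_G\gamma_G\tr(P_FP_G)=-\rho(1-\rho)^{2n}\tr\big(\Pi(\cK)\Pi(\cL)\big).$$
Finally, $\int_0^1\rho(1-\rho)^{2n}d\rho=c_n$.
\end{proof}

For the equality cases we need to know the range of $\Pi(\cK)$.

\begin{lemma}\label{lem-range}
Let $\cK$ be a $k$-tuple of compact convex sets, with $k\leq n-1$ and $\Up(\cK)>0$. Then the range of $\Pi(\cK)$ contains $\lin(K_1+\dots+K_k)$.
\end{lemma}

\begin{proof}
Let $e\in\Sn$ and $T_t=I+(t-1)e\otimes e$ for $t\geq1$. The Jacobian of $T_t$ on a subspace $E$ is
\begin{equation}\label{eq-rank-one}
\big(1+(t^2-1)|P_Ee|^2\big)^{1/2}.
\end{equation}
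Its derivative in $t$ is at most $t|P_Ee|^2$. For polytopes, Lemma \ref{lem-first}, \eqref{eq-compare} and \eqref{eq-Pi-faces} thus give $\frac d{dt}\Up(T_t\cK)\leq t^{n+1}\langle\Pi(\cK)e,e\rangle$. Hence
$$\Up(T_t\cK)\leq\Up(\cK)+t^{n+2}\langle\Pi(\cK)e,e\rangle,\qquad t\geq1,$$
and by continuity this holds for all compact convex sets.

Suppose now that $\Pi(\cK)e=o$. Then $\Up(T_t\cK)$ is bounded in $t$. Choose linearly independent vectors $w_i\in K_i-K_i$. If $e$ were not orthogonal to some $\lin K_i$, we could move $w_i$ slightly within the convex set $K_i-K_i$ so that $\langle w_i,e\rangle\neq0$, keeping the vectors independent. Each $K_r$ contains a translate of $[o,w_r]$. By monotonicity and \eqref{eq-rank-one}, applied to the span of $w_1,\dots,w_k$, we would get $\Up(T_t\cK)\to\infty$. So the kernel of the symmetric matrix $\Pi(\cK)$ is orthogonal to every $\lin K_i$.
\end{proof}

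\begin{proof}[Proof of Theorem \ref{thm-main}]
The matrices $\Pi(\cK)$ and $\Pi(\cL)$ are positive semi-definite, so the trace of their product is non-negative. Thus \eqref{eq-main} follows from Proposition \ref{prop-deficit}.

If equality holds and $\Up(\cK)\Up(\cL)>0$, this trace vanishes. The ranges of the two matrices are then orthogonal. By Lemma \ref{lem-range}, so are $E=\lin(\sum K_i)$ and $E'=\lin(\sum L_i)$.

Conversely, let $E\perp E'$. After translations, $K_i\subseteq E$ and $L_r\subseteq E'$ for all $i,r$. The map $(x,y)\mapsto x+y$ embeds $E\times E'$ isometrically in $\R^n$. Hence $\Up(\cK,\cL)=\Up(\cK\boxtimes\cL)$, and equality follows from \eqref{eq-product}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-BW}]
Put $\cK_i=(K_i[\alpha_i])$, so that $\Up(\cK_i)=\alpha_i!V_{\alpha_i}(K_i)$. For any $i\neq r$, repeated use of \eqref{eq-main} gives
\begin{equation}\label{eq-chain}
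\Up(\cK_1,\dots,\cK_m)\leq\Up(\cK_i,\cK_r)\prod_{q\neq i,r}\Up(\cK_q)\leq\prod_{q=1}^m\Up(\cK_q).
\end{equation}
By \eqref{eq-Up}, this is the required inequality.

If $\dim K_q\geq\alpha_q$ for all $q$, the last product is positive. Equality then forces $\Up(\cK_i,\cK_r)=\Up(\cK_i)\Up(\cK_r)$, and so $\lin K_i\perp\lin K_r$, for all $i\neq r$. The converse follows by induction on $m$ from the last paragraph of the previous proof.
\end{proof}

\section{Log-convexity along linear images}

We now prove Theorem \ref{thm-logconvex} and Corollary \ref{cor-position}. The second derivative of \eqref{eq-faces} contains a term of indefinite sign. Lemma \ref{lem-parts} allows us to rewrite the whole expression as a sum of squares. For a symmetric matrix $A$ and an orthogonal projection $P$, put
$$a=\tr(AP),\qquad\beta=\tr(PAP^\perp A)\geq0 .$$
Here $\beta$ is the squared Hilbert--Schmidt norm of $P^\perp AP$.

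\begin{proposition}\label{prop-second}
Let $\cK$ be a tuple of polytopes, let $A$ be symmetric, and let $g(s)=\Up(e^{sA}\cK)$. Then
$$g(0)=\cI[1],\qquad g'(0)=\cI[a],\qquad g''(0)=\cI\big[a^2+\beta+2\pi|PAz|^2\big].$$
\end{proposition}

\begin{proof}
The square of $J_F(e^{sA})$ is the determinant of $P_Fe^{2sA}P_F$ on $\lin F$. With $P=P_F$, expanding its logarithm gives
$$\log J_F(e^{sA})=sa+s^2\big(\tr(PA^2)-\tr(PAPA)\big)+O(s^3)=sa+s^2\beta+O(s^3).$$
So the first two derivatives of $J_F(e^{sA})$ at $0$ are $a$ and $a^2+2\beta$. Lemma \ref{lem-first} gives $g'(0)=\cI[a]$. We differentiate the formula of that lemma once more and use \eqref{eq-angle-der}. With
$$a^\perp=\tr(AP^\perp)=\tr A-a,\qquad b=2\pi\langle Az,z\rangle-a^\perp,$$
we obtain
\begin{equation}\label{eq-raw}
g''(0)=\cI[a^2+2\beta+ab].
\end{equation}

By \eqref{eq-id1}, $\cI[b]=0$, and therefore $\cI[ab]=-\cI[a^\perp b]$. Identity \eqref{eq-id1} for the matrix $A^2$ reads
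$$\cI[\tr(A^2P^\perp)]=2\pi\,\cI[|Az|^2].$$
We add this to \eqref{eq-id2}. Since $\tr(A^2P^\perp)-\tr(AP^\perp AP^\perp)=\beta$, the sum is
$$\cI\big[(a^\perp)^2+\beta\big]=2\pi\,\cI\big[a^\perp\langle Az,z\rangle+|PAz|^2\big].$$
In other words, $\cI[a^\perp b]=\cI[\beta-2\pi|PAz|^2]$. Substituting in \eqref{eq-raw} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-logconvex}]
Let $g(s)=\Up(e^{sA}\cK)>0$. For polytopes, Proposition \ref{prop-second} and the Cauchy--Schwarz inequality give
$$g(0)g''(0)\geq\cI[1]\,\cI[a^2]\geq\cI[a]^2=g'(0)^2.$$
Applying this to $e^{sA}\cK$, we see that $\log g$ is convex. The general case follows by approximation.

Now let the $K_i$ be convex bodies, and suppose that $\log g$ is not strictly convex. Then it is affine on an interval and, being real analytic, it is affine on $\R$. Let $a_1\geq\dots\geq a_n$ be the eigenvalues of $A$, and let $Q$ be the unit cube spanned by an orthonormal basis of eigenvectors. Each $K_i$ lies between two homothetic copies of $Q$. So $g(s)$ lies between two positive constant multiples of
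$$V_k(e^{sA}Q)=\sum_{i_1<\dots<i_k}e^{s(a_{i_1}+\dots+a_{i_k})}.$$
Letting $s\to\pm\infty$, we find that the slope of $\log g$ equals both $a_1+\dots+a_k$ and $a_{n-k+1}+\dots+a_n$. As $1\leq k\leq n-1$, all the eigenvalues coincide.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-position}]
Put $\cK=(K[j])$. By \eqref{eq-Pi}, the measure $S_j(K,\cdot)$ is isotropic exactly when $\tr(\Pi(\cK)A)=0$ for all symmetric $A$ with $\tr A=0$. If $K$ is in minimal $V_j$-position, this holds by \eqref{eq-Pi-der}.

Conversely, assume isotropy and let $T\in SL(n)$ be non-orthogonal. Write $T=Ue^A$, where $U$ is orthogonal and $A\neq0$ is symmetric with $\tr A=0$. The function $s\mapsto\log V_j(e^{sA}K)$ is strictly convex by Theorem \ref{thm-logconvex}, and its derivative at $0$ vanishes by \eqref{eq-Pi-der}. Hence $V_j(TK)=V_j(e^AK)>V_j(K)$.
\end{proof}

\section{A stability result for the Betke--Weil inequality}

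Proposition \ref{prop-deficit} shows that near equality makes the matrices $\Pi$ of the different sets almost orthogonal. The three lemmas below turn this into geometric information. When $E$ is a hyperplane, the convexity used in the first lemma is the classical convexity along shadow systems \cite{Sh}.

\begin{lemma}\label{lem-projection}
Let $1\leq j\leq n-1$, let $K$ be a compact convex set, and let $E$ be a subspace. Then
$$V_j(K)-\frac1{j!}\tr\big(\Pi(K[j])P_{E^\perp}\big)\leq V_j(K|E)\leq V_j(K).$$
\end{lemma}

\begin{proof}
By continuity, we may assume that $K$ is a polytope. Let $A=P_{E^\perp}$ and
$$f(t)=j!\,V_j\big((P_E+tA)K\big),\qquad t\geq0.$$
Then $g(s):=f(e^s)=\Up(e^{sA}(K[j]))$. For every orthogonal projection $P$, the matrix $PAP$ is positive semi-definite. Since $A^2=A$, we have $a\geq0$ and
$$\beta=a-\tr\big((PAP)^2\big)\geq a-a^2.$$
Proposition \ref{prop-second}, applied to $e^{sA}K$, now gives $g''(s)\geq g'(s)\geq0$ for all $s$. As $t^2f''(t)=g''(s)-g'(s)$ for $t=e^s$, the continuous function $f$ is convex and non-decreasing on $[0,\infty)$. Hence $f(1)-f'(1)\leq f(0)\leq f(1)$. By \eqref{eq-Pi-der}, $f'(1)=\tr(\Pi(K[j])A)$.
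\end{proof}

\begin{remark}
Sum the first inequality over the coordinate hyperplanes and use \eqref{eq-Pi-bounds}. This gives
$$(n-j)V_j(K)\leq\sum_{i=1}^nV_j(K|e_i^\perp),$$
an inequality conjectured by Campi and Gronchi \cite{CG}. See \cite{CG,CGG} for zonoids and for $j\in\{1,n-2,n-1\}$.
\end{remark}

\begin{lemma}\label{lem-matrices}
Let $\alpha_1,\dots,\alpha_m$ be positive integers with sum $n$. Let $M_1,\dots,M_m$ be symmetric matrices with $0\leq M_i\leq I$ and $\tr M_i=\alpha_i$, and put $\eta=\sum_{i\neq r}\tr(M_iM_r)$. If $\eta<1/2$, there is an orthogonal decomposition $\R^n=E_1\oplus\dots\oplus E_m$ with $\dim E_i=\alpha_i$ and $\tr(M_iP_{E_i^\perp})\leq6\eta$ for all $i$.
\end{lemma}

\begin{proof}
The matrix $M=\sum M_i$ has trace $n$, so $\tr M^2\geq n$. Hence
$$\sum_i\tr(M_i-M_i^2)=n-\tr M^2+\eta\leq\eta.$$
Let $Q_i$ be the spectral projection of $M_i$ for the eigenvalues greater than $1/2$. A number $\mu\in[0,1]$ is within $2\mu(1-\mu)$ of the set $\{0,1\}$. So the trace norm of $M_i-Q_i$ is at most $2\eta<1$, and $Q_i$ has rank $\alpha_i$. Also $Q_i\leq2M_i$, which gives $\sum_{i\neq r}\tr(Q_iQ_r)\leq4\eta$.

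Choose an orthonormal basis of the range of each $Q_i$, and let $W$ be the $n\times n$ matrix whose columns are these vectors. In the Hilbert--Schmidt norm,
$$\|W^tW-I\|^2=\sum_{i\neq r}\tr(Q_iQ_r)\leq4\eta.$$
Write $W=U(W^tW)^{1/2}$ with $U$ orthogonal. Since $|\sqrt\mu-1|\leq|\mu-1|$ for $\mu\geq0$, we have $\|W-U\|^2\leq4\eta$.

Let $E_i$ be spanned by the columns of $U$ that correspond to $Q_i$. Then $\tr(Q_iP_{E_i^\perp})$ is the sum of the squared distances to $E_i$ of the corresponding columns of $W$, so it is at most $4\eta$. Replacing $Q_i$ by $M_i$ adds at most $2\eta$.
\end{proof}

\begin{lemma}\label{lem-width}
Let $1\leq j\leq n-1$ and $\delta\geq0$. Let $K$ be a compact convex set with $\dim K\geq j$, and let $E$ be a $j$-dimensional subspace with $V_j(K|E)\geq(1-\delta)V_j(K)$. Then
$$\diam(K|E^\perp)\leq2j\sqrt{2\delta}\,\diam K.$$
\end{lemma}

\begin{proof}
We may assume $\delta\leq1/2$, since otherwise the claim is trivial. Fix a unit vector $e\in E^\perp$, and let $w$ be the width of $K$ in the direction $e$. It suffices to bound $w$.

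Put $D=K|E$ and $K'=K|(E\oplus\R e)$. Let $S$ be the surface area measure of $K'$ in the $(j+1)$-dimensional space $E\oplus\R e$. Its total mass is $2V_j(K')\leq2V_j(K)$. By Cauchy's projection formula,
$$\int\big(1-|\langle u,e\rangle|\big)dS(u)=2V_j(K')-2V_j(D)\leq2\delta V_j(K).$$
For unit vectors $\theta\in E$ and $u$, we have $\langle u,\theta\rangle^2\leq2(1-|\langle u,e\rangle|)$. The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{eq-upper}
V_j(K'|\theta^\perp)=\frac12\int|\langle u,\theta\rangle|\,dS(u)\leq\sqrt{2\delta}\,V_j(K).
\end{equation}

There are $x,y\in K'$ with $x-y=we+d$ and $d\in E$. Choose $\theta$ parallel to $d$, or arbitrarily if $d=o$. Then $K'|\theta^\perp$ contains a segment of length $w$ parallel to $e$, and its projection along $e$ is $D|\theta^\perp$. After Steiner symmetrization in the direction $e$, it contains a bipyramid of total height $w$ over $D|\theta^\perp$. Hence
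$$V_j(K'|\theta^\perp)\geq\frac wj\,V_{j-1}(D|\theta^\perp)\geq\frac wj\cdot\frac{V_j(D)}{\diam K}\geq\frac{w\,V_j(K)}{2j\diam K}.$$
Comparison with \eqref{eq-upper} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stability}]
Put $\cK_i=(K_i[\alpha_i])$ and $M_i=\Pi(\cK_i)/\Up(\cK_i)$. By \eqref{eq-Pi-bounds}, $0\leq M_i\leq I$ and $\tr M_i=\alpha_i$. For $i\neq r$, the hypothesis, \eqref{eq-chain} and Proposition \ref{prop-deficit} give
$$1-\varepsilon\leq\frac{\Up(\cK_i,\cK_r)}{\Up(\cK_i)\Up(\cK_r)}\leq1-c_n\tr(M_iM_r).$$
So the number $\eta$ of Lemma \ref{lem-matrices} is at most $n^2\varepsilon/c_n$.

If $\eta<1/2$, that lemma and Lemma \ref{lem-projection} provide a decomposition with
$$V_{\alpha_i}(K_i|E_i)\geq(1-6\eta)V_{\alpha_i}(K_i),\qquad i=1,\dots,m.$$
If $\eta\geq1/2$, these inequalities hold for every orthogonal decomposition with $\dim E_i=\alpha_i$. The bound on the diameters follows from Lemma \ref{lem-width} with $\delta=6\eta$.
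\end{proof}

Finally, we show that the powers of $\varepsilon$ in Theorem \ref{thm-stability} cannot be improved, for any $n$ and any multiplicities.

\medskip
\noindent{\bf Example.} Split the standard basis into consecutive blocks of sizes $\alpha_1,\dots,\alpha_m$. In the last block, replace $e_n$ by $w=e_n\cos\theta+e_1\sin\theta$, where $0<\theta<\pi/2$. Each block is still orthonormal. Let $K_i$ be the unit cube spanned by the $i$-th block. Then $V_{\alpha_i}(K_i)=1$ and
$$V_n\Big(\sum_i\lambda_iK_i\Big)=\cos\theta\prod_i\lambda_i^{\alpha_i}.$$
So the hypothesis of Theorem \ref{thm-stability} holds with $\varepsilon=1-\cos\theta\leq\sin^2\theta$.

For any orthogonal decomposition $\R^n=E_1\oplus\dots\oplus E_m$, we have
$$\sqrt\varepsilon\leq\sin\theta=\langle e_1,w\rangle\leq|P_{E_1^\perp}e_1|+|P_{E_m^\perp}w|.$$
Thus, for $i=1$ or $i=m$, some edge vector of $K_i$ is at distance at least $\sqrt\varepsilon/2$ from $E_i$. For this $i$, we get $\diam(K_i|E_i^\perp)\geq\sqrt\varepsilon/2$. By Hadamard's inequality, we also get $V_{\alpha_i}(K_i|E_i)\leq\sqrt{1-\varepsilon/4}\leq1-\varepsilon/8$. $\square$

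\end{document}
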